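\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\wF}{\widetilde{\mathcal{F}}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\bd}{\partial_\infty}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Minimality and Unique Ergodicity of Horocycle Flows on Foliated 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when Hedlund's theorem holds for a minimal $C^2$ foliation of a closed 3-manifold by hyperbolic surfaces: the leafwise horocycle flow is minimal if and only if the foliation is not the weak stable foliation of a topological Anosov flow. For smooth foliations with a H\"older leafwise metric and no invariant transverse measure, minimality implies unique ergodicity. We also construct a compact lamination whose affine action is minimal and whose horocycle flow is not, which answers a question of Mart\'inez--Matsumoto--Verjovsky \cite{MMV16} in the negative.
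\end{abstract}

{\bf Keywords}: Horocycle flow, minimality, unique ergodicity, foliations, Anosov flows.

{\bf MSC}: 37B05; 37C86; 37D20; 37D40; 57R30.

\tableofcontents

\section{Introduction}

Mart\'inez, Matsumoto and Verjovsky \cite{MMV16} raised the problem of extending Hedlund's theorem from closed hyperbolic surfaces to compact laminations with hyperbolic leaves. We solve this problem for $C^2$ foliations of closed 3-manifolds, and we show that the criterion they proposed fails for general laminations.

A flow is \textbf{minimal} if all its orbits are dense, and \textbf{uniquely ergodic} if it has only one invariant probability measure. The horocycle flow of a closed hyperbolic surface has both properties, by theorems of Hedlund \cite{Hed36} and Furstenberg \cite{Fur73}. Now let $(M,\F)$ be a compact lamination by oriented hyperbolic surfaces. Such laminations are plentiful, by Candel's uniformization theorem \cite{Can93}. The unit tangent bundle $T^1\F$ carries a geodesic flow and a horocycle flow, which together define an action of the affine group of the line. We call it the \textbf{affine action}. If the horocycle flow is minimal, then so is the affine action, and then $\F$ is minimal, that is, all its leaves are dense.

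Minimality of $\F$ is not sufficient. If $\F$ is the weak stable foliation of an Anosov flow, the vectors that point to the common ideal endpoint of the orbits in each leaf form a proper closed invariant set. This leaves two questions.

\begin{ques}[Hedlund's problem for laminations]\cite{MMV16}\label{q1}
For which compact minimal laminations by hyperbolic surfaces is the horocycle flow minimal?
\end{ques}

\begin{ques}\cite{MMV16}\label{q2}
Does minimality of the affine action imply minimality of the horocycle flow?
\end{ques}

Several classes are understood. The affine action of a minimal lamination with an invariant transverse measure is minimal \cite{MMV16}. Homogeneous foliations were studied by Alcalde Cuesta and Dal'Bo \cite{AD15}. Alcalde Cuesta, Dal'Bo, Mart\'inez and Verjovsky proved that the horocycle flow is minimal when no leaf is simply connected \cite{ADMV16}, and that it is minimal and uniquely ergodic for minimal Riemannian foliations \cite{ADMV20}. Bonatti and G\'omez-Mont \cite{BG01} obtained unique ergodicity for suspensions of projective actions without invariant measure. Closest to our work, Matsumoto \cite{Mat17} answered Question \ref{q2} positively in codimension one. His theorem reduces Question \ref{q1} in dimension three to deciding when the affine action is minimal. To our knowledge, this has remained open for foliations that have simply connected leaves and no invariant transverse measure.

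Our main theorem says that the Anosov examples are the only obstruction.

\begin{thm}\label{main}
Let $\F$ be a minimal $C^2$ foliation by oriented hyperbolic surfaces of a closed oriented 3-manifold $M$. The following are equivalent:
\begin{enumerate}[(1)]
\item the horocycle flow is minimal;
\item the affine action is minimal;
\item $\F$ is not the weak stable foliation of a topological Anosov flow.
\end{enumerate}
\end{thm}

The new implication is (3)$\Rightarrow$(2). In the smooth case, a rigidity theorem of Ghys makes the exceptions explicit.

\begin{cor}\label{smooth}
If $\F$ is moreover $C^\infty$, then its horocycle flow is minimal unless $\F$ is topologically conjugate to the weak stable foliation of an algebraic Anosov flow. In particular, the horocycle flow is minimal whenever $M$ is hyperbolic.
\end{cor}

We also obtain an analogue of Furstenberg's theorem. Its H\"older assumption is satisfied by the uniformization of any smooth metric \cite{DNS14}.

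\begin{thm}\label{ue}
Let $\F$ be as in Theorem \ref{main}, of class $C^\infty$, with H\"older continuous leafwise metric and with no invariant transverse measure. If $\F$ satisfies (3), then its horocycle flow is uniquely ergodic.
\end{thm}

Finally, the answer to Question \ref{q2} is negative.

\begin{thm}\label{counter}
There is a compact lamination by hyperbolic surfaces whose affine action is minimal and whose horocycle flow is not minimal.
\end{thm}

This lamination has totally disconnected transversals. We do not decide Question \ref{q2} for smooth foliations of higher codimension, nor Question \ref{q1} below class $C^2$.

The proof of Theorem \ref{main} starts from an argument of Feng and Ures \cite[Section 4]{FU24}, developed for the accessibility of partially hyperbolic diffeomorphisms and building on Calegari \cite{Cal00} and Fenley \cite{Fen02}. They take an invariant family of subsets of the ideal circles of the leaves. If one of these subsets is not dense, they move into a complementary arc and return to a compact set by deck transformations. The family collapses to one distinguished ideal point in each leaf, and the geodesics that end at these points form a topological Anosov flow; see also \cite{Cal06}. In their setting, a regulating center flow makes the ideal points vary continuously from leaf to leaf. We have no such flow, the foliation may branch, and our family is only upper semicontinuous. The main task is to recover continuity.

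In Section \ref{infinity}, we view a proper closed invariant set $K$ of the affine action as a family of subsets of the ideal circles. We integrate the derivative of holonomy over large circular arcs facing away from $K$, and show that the resulting function $\lambda$ is integrable on $M$. The nonlinearity of holonomy then converges along many rays.

In Section \ref{nonaffine}, we suppose that this limit depends on the ray. Since circular arcs are connected, this gives a lower bound for $\lambda$. Comparing the two bounds, we find that holonomy cannot be large in two different directions from the same point. The use of connectedness at infinity to compare distortion appears in Ghys \cite{Ghy93} and Filimonov--Kleptsyn \cite{FK14}. Section \ref{affine} treats the other case, in which holonomy has bounded distortion.

In both cases we get a continuous distinguished ideal point, and Theorem \ref{main} follows in Section \ref{proof}. Theorems \ref{ue} and \ref{counter} are proved in Sections \ref{sec-ue} and \ref{sec-counter}.

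\section{Preliminaries}

The letters $c$ and $C$ stand for positive constants whose values may change.

\subsection{Laminations by hyperbolic surfaces}

The leaves of $\F$ carry metrics of curvature $-1$, which vary continuously on $M$ together with their leafwise derivatives. We write $d$ and $dA$ for distance and area in the universal cover of a leaf. Let $X=T^1\F$, with projection $\pi:X\to M$ and fibers $X_x$. The geodesic flow $g_t$ and the stable horocycle flow $h_s$ satisfy
\[
g_th_s=h_{se^{-t}}g_t .
\]

If $L$ is the universal cover of a leaf and $x\in L$, we identify $X_x$ with the ideal circle $\bd L$ by following geodesic rays. A closed set $K\subset X$ is invariant under the affine action exactly when, for each $L$, the sets $K_x=K\cap X_x$ with $x\in L$ all correspond to the same set $K_L\subset\bd L$. The map $x\mapsto K_x$ is upper semicontinuous.

If $\F$ is minimal and $U\subset M$ is open and non-empty, then by compactness every leafwise disc of sufficiently large radius meets $U$. We also use two facts about $\HH$.
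\begin{itemize}
\item[(H1)] Let $x,z\in\HH$ and $\eta\in\bd\HH$. If the angle at $x$ between $z$ and $\eta$ is at least $\theta$, then $x$ is within $C(\theta)$ of the ray $[z,\eta)$, and the angle at $z$ between $x$ and $\eta$ is at most $C(\theta)e^{-d(x,z)}$.
\item[(H2)] The angular metrics on $\bd\HH$ seen from $x$ and from $z$ differ by a factor at most $e^{d(x,z)}$.
\end{itemize}

\subsection{Holonomy}

Let $\F$ be as in Theorem \ref{main}, and let $\wF$ be its lift to the universal cover $\wM$. There are no compact leaves. By Novikov's theorem \cite{Nov65}, the leaves of $\wF$ are planes, and a transversal meets each of them at most once.

Fix a smooth flow $\tau_t$ transverse to $\F$. For $x,z$ in one leaf of $\wF$, define $H_{x,z}(t)$ by requiring that $\tau_t(x)$ and $\tau_{H_{x,z}(t)}(z)$ lie in the same leaf. This is an increasing $C^2$ diffeomorphism between intervals around $0$. Put
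\[
J(x,z)=H_{x,z}'(0),\qquad N(x,z)=H_{x,z}''(0)/H_{x,z}'(0).
\]
The chain rule gives
\begin{equation}\label{cocycle}
J(x,z)=J(x,y)J(y,z),\qquad N(x,z)=N(x,y)+J(x,y)N(y,z).
\end{equation}
Both $|\log J|$ and $|N|$ are bounded on pairs at bounded distance.

A \emph{chain} from $x$ is a finite or infinite sequence $z_0=x,z_1,\dots$ in one leaf, with $d(z_k,z_{k+1})\le3$. Its \emph{shift} by $t$ is the sequence $z_k^t=\tau_{H_{x,z_k}(t)}(z_k)$, when this is defined. The next lemma is the classical estimate of Schwartz \cite{Sch63} and Sacksteder \cite{Sac65}.

\begin{lem}\label{distortion}
For every $\epsilon>0$ there is $\kappa>0$ with the following property. If a chain from $x$ satisfies $\sum_kJ(x,z_k)\le S$, then for $|t|\le\kappa/S$ every $H_k=H_{x,z_k}$ is defined at $t$, and
\[
|H_k(t)|\le\epsilon,\qquad \tfrac12\le H_k'(t)/J(x,z_k)\le2 .
\]
\end{lem}

\begin{proof}
Suppose that this holds for all indices $j<k$. Then $|H_j(t)|\le2|t|J(x,z_j)\le2\kappa$, so $H_k$ is defined at $t$ if $\kappa$ is small. Moreover,
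\[
|\log H_k'(t)-\log H_k'(0)|\le C\sum_{j<k}|H_j(t)|\le2C\kappa\le\log2 ,
\]
and hence $|H_k(t)|\le2\kappa\le\epsilon$.
\end{proof}

\begin{lem}\label{straighten}
For every $\alpha>0$ there is $\epsilon>0$ with the following property. Let $(z_k)$ be points in order along a geodesic, with consecutive distances in $[1,2]$. If a shift moves each $z_k$ by at most $\epsilon$, then the shifted chain is a uniform quasi-geodesic within $\alpha$ of the geodesic with the same endpoints. The tangent vectors of the two geodesics at corresponding points are $\alpha$-close.
\end{lem}

\begin{proof}
The leafwise metric is uniformly continuous. So the broken geodesic through the shifted points has sides of length between $1/2$ and $3$, and its angles tend uniformly to $\pi$ as $\epsilon\to0$. Such a broken geodesic in $\HH$ is uniformly $C^1$-close to a geodesic.
\end{proof}

\subsection{Anosov flows}

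We use the definition of topological Anosov flow given in \cite{BFP23}. The first statement below comes from work of Inaba--Matsumoto and Paternain.

\begin{thm}\cite[Section 5]{BFP23}\label{taf}
Let $\phi$ be a flow on a closed 3-manifold, generated by a continuous non-singular vector field.
\begin{enumerate}[(i)]
\item If $\phi$ is expansive and preserves each leaf of a two-dimensional foliation, then it is a topological Anosov flow.
\item If $\phi$ is a topological Anosov flow, then the orbits in each lifted weak stable leaf are uniform quasi-geodesics with a common forward ideal point.
\end{enumerate}
\end{thm}

\begin{thm}\cite{Ghy93}\label{ghys}
A smooth Anosov flow on a closed 3-manifold whose weak stable foliation is smooth is orbit equivalent to an algebraic Anosov flow.
\end{thm}

Up to finite covers, the algebraic flows are the geodesic flows of closed hyperbolic surfaces and the suspensions of hyperbolic automorphisms of $\mathbb{T}^2$.

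\section{Invariant Sets at Infinity}\label{infinity}

In Sections \ref{infinity}--\ref{affine}, $\F$ is as in Theorem \ref{main} and the affine action is not minimal. We fix a minimal closed invariant set $K\subsetneq X$.

\subsection{Collapsing a non-dense set}

The first lemma is the argument of \cite{FU24} described in the introduction. It holds for every compact minimal lamination.

\begin{lem}\label{collapse}
\begin{enumerate}[(i)]
\item Every $K_x$ is non-empty and has empty interior.
\item For every $\theta>0$ there is $\theta'>0$ such that each arc of length $\theta$ in a fiber of $X$ contains an arc of length $\theta'$ disjoint from $K$.
\item For some $x$, the set $K_x$ is a single vector.
\end{enumerate}
\end{lem}

\begin{proof}
The sets $\pi(K)$ and $\{x:K_x=X_x\}$ are closed and saturated. So the first is $M$ and the second is empty. Suppose that $K_L$ contains an arc, and follow a ray to an interior point of that arc. Along the ray, the angle subtended by the arc tends to $2\pi$. At an accumulation point $x$ of the ray in $M$ we get $K_x=X_x$, a contradiction. This proves (i).

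Each arc of length $\theta$ now contains a closed subarc disjoint from $K$, and this persists for nearby arcs. The space of arcs of length $\theta$ is compact, so (ii) follows.

Follow instead a ray to a point outside $K_L$. The angle subtended by $K_L$ tends to zero. By (H2), the open set $\{x:\diam K_x<\epsilon\}$ contains arbitrarily large leafwise discs, so it is dense. Baire's theorem gives (iii).
\end{proof}

\subsection{An integrable function}

Let $\omega$ be the 1-form that defines $\F$ and takes the value $1$ on the generator of $\tau$. Let $m$ be the measure $dA\wedge\omega$ on $M$. Consider the space of pairs $(x,z)$ lying in one leaf of $\wF$, modulo deck transformations. On this space, the two pullbacks of $\omega$ are related by $\omega_z=J(x,z)\omega_x$. Fubini's theorem therefore gives the mass transport identity
\begin{equation}\label{transport}
\int_M\!\int \psi(x,z)J(x,z)\,dA(z)\,dm(x)=\int_M\!\int\psi(x,z)\,dA(x)\,dm(z)
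\end{equation}
for every measurable $\psi\ge0$.

For $\theta>0$ and an integer $R\ge1$, let $D_R^\theta(x)$ be the set of points $z$ in the lifted leaf of $x$ such that $R\le d(x,z)\le R+1$ and the direction from $x$ to $z$ is at angle more than $\theta$ from $K_x$. Define
\[
\lambda_R^\theta(x)=\int_{D^\theta_R(x)}J(x,z)\,dA(z),\qquad \lambda^\theta=\liminf_{R\to\infty}\lambda_R^\theta .
\]
Let $E=\{x\in M:\diam K_x\ge\pi/2\}$.

\begin{prop}\label{integrable}
For every $\theta>0$,
\[
\sup_R\int_M\lambda_R^\theta\,dm<\infty\qquad\text{and}\qquad\sum_R\int_E\lambda_R^\theta\,dm<\infty .
\]
In particular, $\lambda^\theta$ is integrable and vanishes almost everywhere on $E$.
\end{prop}

\begin{proof}
Fix $z$ in a leaf $L$ and a point $\eta\in K_L$. If $z\in D_R^\theta(x)$, then by (H1) the point $x$ is at bounded distance from the point of $[z,\eta)$ at distance $R$ from $z$. The set of such $x$ has area bounded independently of $z$ and $R$. The first estimate follows from \eqref{transport}.

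Suppose in addition that $x\in E$. Then (H1) and (H2) give
\[
ce^{-d(x,z)}\le\diam K_z\le Ce^{-d(x,z)} .
\]
So $z$ determines $R$ up to a bounded error, and \eqref{transport} gives the second estimate. The last assertion follows from Fatou's lemma.
\end{proof}

By Lemma \ref{collapse}(ii), we may fix $\theta_0>0$ such that each $X_x$ contains an arc of length $\theta_0$ at angle more than $\theta_0$ from $K_x$.

\subsection{Summable directions}

\begin{defn}
The \emph{weight} of $v\in X_x$ is $w(v)=\sum_{k\ge0}J(x,\pi g_kv)$, computed in $\wM$. If $w(v)<\infty$, we call $v$ and its ideal point \emph{summable}.
\end{defn}

For summable $v$, the limit $N(v)=\lim_kN(x,\pi g_kv)$ exists by \eqref{cocycle}. Neither summability nor this limit changes if the ray is replaced by a quasi-geodesic chain at bounded distance from it. We write $N_x(\eta)=N(v)$, where $\eta$ is the ideal point of $v$. Then
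\begin{equation}\label{basepoint}
N_x(\eta)=N(x,y)+J(x,y)N_y(\eta).
\end{equation}

\begin{lem}\label{exists}
There is a summable vector outside $K$.
\end{lem}

\begin{proof}
Let $V_x\subset X_x$ be the set of vectors at angle more than $\theta_0$ from $K_x$. In polar coordinates,
\[
\int_{V_x}J(x,\pi g_Rv)\,dv\le Ce^{-R}\lambda_R^{\theta_0}(x).
\]
Integrate over $M$ and sum over $R$. By Proposition \ref{integrable}, for almost every $x$, almost every vector of $V_x$ is summable.
\end{proof}

\begin{lem}\label{persist}
Let $v\in X_x$ be summable. For small $t$ there are summable vectors $v^t$ at $\tau_t(x)$ such that $v^t\to v$ and $N(v^t)\to N(v)$ as $t\to0$.
\end{lem}

\begin{proof}
Shift the chain $z_k=\pi g_kv$ by Lemma \ref{distortion}, and let $v^t$ point to the ideal endpoint given by Lemma \ref{straighten}. Then $v^t\to v$, and $v^t$ is summable because $J(z_0^t,z_k^t)\le2J(x,z_k)$. By the same bound and \eqref{cocycle}, the continuous functions $t\mapsto N(z_0^t,z_k^t)$ converge uniformly to $N(v^t)$.
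\end{proof}

For an arc $I\subset\bd L$ with summable endpoints $\eta_1,\eta_2$, define its \emph{gap} at $x\in L$ by $\Delta_x(I)=|N_x(\eta_1)-N_x(\eta_2)|$. By \eqref{basepoint},
\begin{equation}\label{scale}
\Delta_x(I)=J(x,y)\Delta_y(I).
\end{equation}

\begin{lem}\label{variation}
Let $I_1,\dots,I_n$ be disjoint arcs with summable endpoints, all at angle more than $\theta$ from $K_x$. Then $\sum_j\Delta_x(I_j)\le C\lambda^\theta(x)$.
\end{lem}

\begin{proof}
Let $W_j$ be the wedge of rays from $x$ to $I_j$. For large $R$, divide the arc of the circle of radius $R$ about $x$ that crosses $W_j$ into pieces of length between $1$ and $2$. Let $y_0,\dots,y_l$ be the division points. By \eqref{cocycle},
\[
|N(x,y_l)-N(x,y_0)|\le C\sum_{i<l}J(x,y_i)\le C\int_{W_j\cap D_R^\theta(x)}J(x,z)\,dA(z).
\]
The left side tends to $\Delta_x(I_j)$ as $R\to\infty$. Sum over $j$ and take the lower limit.
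\end{proof}

We say that we are in the \emph{affine case} if, for every $x$, all summable vectors in $X_x\setminus K_x$ have the same value of $N$. Otherwise we are in the \emph{non-affine case}.

\section{Non-affine Case}\label{nonaffine}

Throughout this section, some fiber contains two summable vectors outside $K$ with different values of $N$.

\subsection{Gaps in every arc}

\begin{lem}\label{gap}
For every $\theta>0$ there is $c>0$ such that, for every $x$, each arc of length $\theta$ in $X_x$ contains a subarc $I$ with summable endpoints and $\Delta_x(I)\ge c$.
\end{lem}

\begin{proof}
By Lemma \ref{persist} and \eqref{scale}, there are a non-empty open set $U\subset M$ and constants $\theta_1,c_1>0$ with the following property. At each $y\in U$ there are two summable vectors, at angle more than $\theta_1$ from $K_y$, whose values of $N$ differ by at least $c_1$. Choose $R_1$ such that every leafwise disc of radius $R_1$ meets $U$.

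Let $I_0\subset\bd L$ be the given arc. By Lemma \ref{collapse}(ii), after decreasing $\theta$ we may assume that it misses $K_L$. Consider the disc of radius $R_1$ centered at distance $T$ from $x$ on the bisector of $I_0$, and take in it a point $y$ that projects to $U$. Fix $T$ so large, in terms of $\theta,\theta_1,R_1$, that $\bd L\setminus I_0$ subtends an angle less than $\theta_1$ at $y$. This complementary arc contains the non-empty set $K_L$, so both vectors at $y$ point into $I_0$. They bound a subarc $I$ with $\Delta_x(I)\ge J(x,y)c_1$. Since $d(x,y)\le T+R_1$, the lemma follows.
\end{proof}

\begin{lem}\label{ae}
For every $x$ and almost every $t$, the set $K_{\tau_t(x)}$ is a single vector.
\end{lem}

\begin{proof}
Lemmas \ref{gap} and \ref{variation} show that $\lambda^{\theta_0}>0$ everywhere. Hence $m(E)=0$, by Proposition \ref{integrable}. So, in each foliation chart, the plaques that meet $E$ in positive area form a transversely null set. If $K_L$ contains two points, then a leafwise neighborhood of the geodesic joining them projects into $E$. Thus $L$ contains one of these plaques. There are countably many holonomy maps, and they preserve null sets.
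\end{proof}

\subsection{Directions of large weight}

\begin{prop}\label{key}
For every $\theta>0$ there is $S$ such that any two vectors in one fiber with weights greater than $S$ make an angle less than $\theta$.
\end{prop}

\begin{proof}
Suppose that $v_1,v_2\in X_x$ make an angle at least $\theta$ and have weights greater than a large number $S$. The constants below may depend on $\theta$, but not on $S$, $x$ or the $v_i$.

Stop each chain $(\pi g_kv_i)_k$ as soon as the sum of the numbers $J(x,\pi g_kv_i)$ exceeds $S$. This sum is then at most $CS$. By Lemmas \ref{distortion} and \ref{straighten}, for $|t|\le c/S$ the two shifted chains follow two geodesic segments starting at $x_t=\tau_t(x)$. These segments make an angle at least $\theta/2$, and each of them, parametrized by arc length as $\gamma:[0,\ell]\to\wM$, satisfies
\begin{equation}\label{heavy}
\sum_{0\le k\le\ell}J(x_t,\gamma(k))\ge cS .
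\end{equation}
For almost every such $t$, the set $K_{x_t}$ is one vector, by Lemma \ref{ae}. So we can choose the segment $\gamma$ to make an angle at least $\theta/4$ with $K_{x_t}$.

Extend $\gamma$ to a complete geodesic. Let $A_k$ be the arc of ideal points on its left whose orthogonal projections lie in $\gamma((k,k+1))$. These arcs are disjoint, and the angle subtended by $A_k$ at $\gamma(k)$ is a universal constant. By Lemma \ref{gap}, $A_k$ contains an arc $I_k$ with $\Delta_{\gamma(k)}(I_k)\ge c$.

Seen from $x_t$, the arcs $A_k$ converge to the direction of $\gamma$ at a universal rate. Hence there are $k_0$ and a small $r>0$, depending only on $\theta$, such that for $k\ge k_0$ and $d(y,x_t)\le r$, the arc $A_k$ is at angle more than $\theta/8$ from $K_y$. For these $y$, Lemma \ref{variation}, \eqref{scale} and \eqref{heavy} give
\[
\lambda^{\theta/8}(y)\ge c\sum_{k_0\le k\le\ell}J(y,\gamma(k))\ge cS-C .
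\]

As $t$ varies, the points $y$ fill a set $B_S\subset M$ whose measure is between $c/S$ and $C/S$. Thus the integral of $\lambda^{\theta/8}$ over $B_S$ stays bounded away from zero, while $m(B_S)\to0$ as $S\to\infty$. Since $\lambda^{\theta/8}$ is integrable, $S$ cannot be arbitrarily large.
\end{proof}

\section{Affine Case}\label{affine}

In the affine case, we replace the weight of $v\in X_x$ by
\[
w_\infty(v)=\sup_{k\ge0}J(x,\pi g_kv).
\]

\begin{lem}\label{affinedistortion}
There is $C$ such that every holonomy map $H=H_{x,z}$ satisfies
\begin{equation}\label{bounded}
|\log H'(t)-\log H'(0)|\le C\big(|t|+|H(t)|\big).
\end{equation}
Consequently, Lemma \ref{distortion} holds under the weaker hypothesis $\sup_kJ(x,z_k)\le S$.
\end{lem}

\begin{proof}
Let $n(x)$ be the common value of $N$ on the summable vectors of $X_x\setminus K_x$, when there are any. By Lemmas \ref{exists} and \ref{persist}, $n$ is defined and bounded on some transverse arc. Every point of $M$ is at bounded leafwise distance from this arc. So by \eqref{basepoint}, $n$ is defined and bounded on $M$, and
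\[
N(x,z)=n(x)-J(x,z)n(z).
\]
Apply this to $\tau_t(x)$ and $\tau_{H(t)}(z)$. We get $|H''/H'|\le C(1+H')$, and integration gives \eqref{bounded}.

For the last assertion, suppose that $|H_{k-1}(t)|\le2\kappa$ for $|t|\le\kappa/S$. Then $H_k$ is defined there and $|H_k(t)|\le C\kappa$. For small $\kappa$, \eqref{bounded} bounds the distortion of $H_k$ by $2$. Hence $|H_k(t)|\le2\kappa$, and the induction continues.
\end{proof}

\begin{prop}\label{keyaffine}
Either every $K_x$ is a single vector, or the conclusion of Proposition \ref{key} holds with $w_\infty$ in place of $w$.
\end{prop}

\begin{proof}
Suppose that the second alternative fails for some $\theta$. For each $n$, take vectors $v_1^n,v_2^n$ at a point $x_n$, making an angle at least $\theta$, with $w_\infty(v_i^n)>n$. Let $z_i^n$ be the first point of the chain $(\pi g_kv_i^n)_k$ with $J(x_n,z_i^n)>n$. Then $J(x_n,z_i^n)\le Cn$ and $d(x_n,z_i^n)\to\infty$.

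By Lemma \ref{affinedistortion}, both finite chains can be shifted by $t=cs/n$ for $s\in[-1,1]$, where $c$ is small and fixed. The maps
\[
s\mapsto H_{x_n,z_i^n}(cs/n)
\]
are uniformly bi-Lipschitz. Let $u_i^n(s)$ be the unit vector at the last point of the shifted chain that points to its first point $\tau_t(x_n)$. The shifts for $s$ and $s'$ differ by at most $C|s-s'|$ along the whole chain. So the maps $u_i^n$ are equicontinuous, by Lemma \ref{straighten}. After passing to a subsequence, their projections to $X$ converge to continuous maps $u_1,u_2:[-1,1]\to X$. Each $u_i$ parametrizes a section of $X$ over a non-trivial transverse arc.

Fix $s$. The two geodesic segments from $\tau_t(x_n)$ to the ends of the shifted chains make an angle at least $\theta/2$. So a given vector of $K_{\tau_t(x_n)}$ makes an angle at least $\theta/4$ with one of them. By (H1), the corresponding vector $u_i^n(s)$ is at distance $o(1)$ from $K$. Therefore the closed sets $u_1^{-1}(K)$ and $u_2^{-1}(K)$ cover $[-1,1]$, and one of them contains an interval.

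Extend the resulting section along plaques, keeping its ideal points fixed. We get a continuous section $u$ of $K$ over an open set $U\subset M$. By Lemma \ref{collapse}(iii) and the minimality of $K$, the vectors that are alone in their fibers are dense in $K$. Those lying over $U$ belong to the graph of $u$. Hence $K_y=\{u(y)\}$ for all $y\in U$. Every leaf meets $U$, so every $K_x$ is a single vector.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The implication (1)$\Rightarrow$(2) is clear. If (3) fails, Theorem \ref{taf}(ii) gives a common forward ideal point for the orbits in each lifted leaf. The vectors pointing to it depend continuously on their base points, because the orbits are uniform quasi-geodesics. They form a proper closed invariant set, so (2)$\Rightarrow$(3). We now prove (3)$\Rightarrow$(2) and (2)$\Rightarrow$(1).

\subsection{The distinguished ideal point}

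\begin{prop}\label{section}
If the affine action is not minimal, there is a continuous section $\xi:M\to X$ whose image is invariant under the affine action.
\end{prop}

\begin{proof}
If we are in the affine case and every $K_x$ is a single vector, then $K$ is the graph of such a section. Otherwise, let $W=w$ in the non-affine case and $W=w_\infty$ in the affine case. The conclusion of Proposition \ref{key} then holds for $W$.

\medskip
\textbf{Claim:} $W$ is unbounded on every fiber.

Suppose that $W$ is bounded on $X_x$, and let $L$ be the lifted leaf of $x$. By Lemma \ref{distortion} or Lemma \ref{affinedistortion}, for all small $t$ the map $z\mapsto\tau_{H_{x,z}(t)}(z)$ is defined on all of $L$ and moves points by a small amount. Moreover, $H'_{x,z}(t)$ is bounded. This map is a uniformly bi-Lipschitz local homeomorphism from the complete surface $L$ to the leaf of $\tau_t(x)$, so it is onto. Hence $J(\tau_t(x),\cdot)$ is bounded, uniformly for small $t$.

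Every point of $M$ is at bounded leafwise distance from this transverse arc. So $J$ is bounded on all pairs of points in a common leaf. But $J(\pi g_kv,\pi v)\to\infty$ for the summable vector $v$ of Lemma \ref{exists}. This proves the claim.

\medskip
Now let
\[
K'=\bigcap_{S>0}\overline{\{v\in X:W(v)>S\}} .
\]
A fixed element of the affine group changes $W$ by a bounded factor, so $K'$ is closed and invariant. By the claim, it meets every fiber.

Given $\theta$, take $S$ as in Proposition \ref{key}, and choose $v\in X_x$ with $W(v)>S$. Since $W$ is lower semicontinuous, $W>S$ on a neighborhood of $v$ in $X$. So each fiber near $X_x$ contains a vector close to $v$ with $W>S$, and all other vectors with $W>S$ in that fiber are within angle $\theta$ of it. It follows that $K'_x$ lies within angle $\theta$ of $v$. As $\theta$ is arbitrary, $K'_x$ is a single vector. The compact set $K'$ is therefore the graph of a continuous section.
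\end{proof}

\subsection{The Anosov flow}

Let $\phi_t=\pi\circ g_t\circ\xi$. Its orbits are the geodesics that end at the distinguished ideal points. The next proposition completes the proof of (3)$\Rightarrow$(2).

\begin{prop}\label{anosov}
The flow $\phi$ is a topological Anosov flow with weak stable foliation $\F$.
\end{prop}

\begin{proof}
Through $\xi$, the affine group acts on $M$, with the leaves as orbits. This group is amenable, so it preserves a probability measure $\mu$. The support of $\mu$ is saturated, hence equal to $M$.

On each lifted leaf, let $b$ be a Busemann function of the distinguished point, with $b\circ\phi_t=b+t$. Up to a constant factor, the only measure on the leaf that is locally invariant under the action is $e^bdA$. Normalize $b$ to vanish on the transversal $t\mapsto\tau_t(x)$. Near $x$, we can then write $\mu=e^bdA\otimes\nu_x$, where $\nu_x$ is a measure of full support on this transversal. The masses of transversals of a fixed small length are uniformly bounded.

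Comparing the normalizations at $x$ and at $z$, we see that the Jacobian of $H_{x,z}$ at $t$, with respect to $\nu_x$ and $\nu_z$, is
\[
\exp\big(b(\tau_{H_{x,z}(t)}z)-b(\tau_tx)\big).
\]
For $z=\phi_1(x)$, this is continuous in $(x,t)$ and equals $e$ at $t=0$. Hence there is $\epsilon>0$ such that
\begin{equation}\label{doubling}
H_{x,\phi_1(x)}\text{ multiplies the measure of subsets of }[-\epsilon,\epsilon]\text{ by at least }2 .
\end{equation}

Suppose that two lifted orbits stay very close for all time, after reparametrization. Let $x$ be a point of the first. The leaf of the second meets the transversal at $\phi_n(x)$ at a parameter $t_n\in[-\epsilon,\epsilon]$. By \eqref{doubling}, the measure of the open interval between $0$ and $t_n$ at least doubles at each step. It is bounded, so $t_0=0$. The orbits thus lie in one leaf, and they pass through the same plaques. They are geodesics at bounded distance in that leaf, so they coincide, with a small difference in time.

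This shows that $\phi$ is expansive, and Theorem \ref{taf}(i) applies. The orbits in a leaf of $\F$ are forward asymptotic, so $\F$ is the weak stable foliation.
\end{proof}

\subsection{From the affine action to horocycles}

The implication (2)$\Rightarrow$(1) is due to Matsumoto \cite{Mat17}; see also \cite{MMV16}. We include a proof for completeness.

Some leaf is not a plane. Otherwise $M=\mathbb{T}^3$ by \cite{Ros68}, and the lifted leaves, which meet each lifted chart in at most one plaque, would have polynomial growth. The leaves have injectivity radius bounded below, so there is a closed leafwise geodesic. Let $v_0$ be tangent to it, and let $H$ be the holonomy of one backward turn. After reversing $v_0$ if necessary, we have $H(a)\le a$ for some $a>0$ as small as we like.

By Lemma \ref{straighten}, each fixed point of $H$ in $[0,a]$ gives a closed orbit of $g$ near that of $v_0$. The union $P$ of these closed orbits is compact. Choose a non-trivial compact interval $I\subset(0,a)$ that either consists of fixed points or contains none. The iterates $H^n$ converge uniformly on $I$ to fixed points. For $t\in I$, let $\eta(t)$ be the ideal endpoint of the shift by $t$ of the backward ray of $v_0$. Backward orbits of $g$ that start at bounded distance from $\tau_t(\pi v_0)$ and end at $\eta(t)$ then approach $P$ uniformly.

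Let $\Omega$ be the open set of vectors near $v_0$ whose plaques have a parameter $t$ in the interior of $I$. For $u\in\Omega$, some vector $h_su$ with $|s|\le1$ has backward ideal point $\eta(t)$.

Assume (2), and take $v\in X$ and a large $T$. By compactness, a bounded element of the affine group moves $g_Tv$ into $\Omega$. So for some bounded $r$ and $s$, the vector $h_sg_{T+r}v$ begins one of the backward orbits above. The vector
\[
g_{-T-r}h_sg_{T+r}v=h_{se^{T+r}}v
\]
is then at distance $o(1)$ from $P$ as $T\to\infty$. Hence every minimal set $Y$ of the horocycle flow meets $P$.

The sets $g_tY$ are also minimal, so $g_\ell Y=Y$ for some $\ell>0$. Their union is then closed and invariant under the affine action, so it is $X$. If $Y\ne X$, we may take $\ell$ least and define a continuous map $\Phi:X\to\mathbb{R}/\ell\mathbb{Z}$ by $\Phi(g_tY)=t$. It is constant on stable horocycles. It is also constant on unstable horocycles, since $\Phi(g_tu)-\Phi(g_tu')$ does not depend on $t$. The two horocycle flows generate the action of $\mathrm{PSL}_2(\mathbb{R})$ on $X$, so $\Phi$ is invariant under $g_t$. This is absurd. Thus $Y=X$, and Theorem \ref{main} is proved. \qed

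\subsection{Smooth foliations}

\begin{proof}[Proof of Corollary \ref{smooth}]
Suppose that the horocycle flow is not minimal. Let $\xi$ and $\phi$ be as constructed above, and put $x_n=\phi_{-n}(x)$. We first show that $J(x,x_n)\to0$ uniformly.

In the non-affine case, vectors of $X_x$ with weight tending to infinity exist and converge to $\xi(x)$. So Proposition \ref{key} gives a uniform bound $w(-\xi(x))\le S$. The tails $s_n=\sum_{k\ge n}J(x,x_k)$ then satisfy $s_n\le SJ(x,x_n)$, and hence $s_{n+1}\le(1-1/S)s_n$.

In the affine case, note that the measures $\nu_x$ have no atoms, since \eqref{doubling} would produce atoms of arbitrarily large mass. So the length and the measure of short transversals tend to zero together. By \eqref{doubling}, a transversal of fixed small length stays short along a backward orbit, and its length tends uniformly to zero. Now \eqref{bounded} gives $J(x,x_n)\to0$.

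Approximate $\xi$, in the leafwise $C^1$ topology, by a smooth vector field $Z$ tangent to $\F$. Its flow uniformly expands $TM/T\F$. The leafwise divergence of $Z$ is close to that of $\xi$, which is $-1$, so the flow uniformly contracts $T\F/\mathbb{R}Z$. The induced flow on $TM/\mathbb{R}Z$ is therefore hyperbolic. Hence $Z$ is Anosov \cite{Doe87}, with weak stable foliation $\F$. Apply Theorem \ref{ghys}. A hyperbolic 3-manifold carries no algebraic Anosov flow.
\end{proof}

\section{Unique Ergodicity}\label{sec-ue}

We prove Theorem \ref{ue} by the equicontinuity method of Marcus \cite{Mar75} and Coud\`ene \cite{Cou09}. It requires the following theorem of Deroin and Kleptsyn.

\begin{thm}\cite[Theorem 1.1]{DK07}\label{dk}
Let $\F$ be a smooth codimension-one foliation of a closed manifold, with a H\"older leafwise metric and no invariant transverse measure. For every $x$ and almost every leafwise Brownian path from $x$, some transverse neighborhood of $x$ has holonomy defined along the whole path, and its length decays exponentially.
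\end{thm}

The displacement of a typical path during the time interval $[n,n+1]$ is $O(\log n)$. So the transverse lengths in Theorem \ref{dk} are summable along a chain that follows the path. Distortion is therefore bounded, and $J$ decays exponentially along the path. A typical Brownian path in $\HH$ has positive speed and stays at sublinear distance from a geodesic ray, whose direction is uniformly distributed. Since $|\log J(y,z)|\le C(1+d(y,z))$, we conclude that, at every $x$, the function $J(x,\cdot)$ decays exponentially along almost every ray.

For a continuous function $f$ on $X$ and $T\ge0$, put
\[
f_T(v)=\int_0^1f(g_{-T}h_sv)\,ds .
\]

\begin{lem}\label{equicontinuous}
The family $(f_T)_{T\ge0}$ is equicontinuous.
\end{lem}

\begin{proof}
Fix $v$ and $\epsilon>0$. In the lifted leaf $L$ of $v$, consider the rays $\gamma_s(r)=\pi(g_{-r}h_sv)$, $r\ge0$. There are $a>0$ and a compact set $G\subset(0,1)$ of measure greater than $1-\epsilon$ such that $J(\pi v,\gamma_s(r))\le Ce^{-ar}$ for all $s\in G$.

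Let $v'$ be at a small distance $\delta$ from $v$, with leaf $L'$ and rays $\gamma'_s$. All errors $o(1)$ below are as $\delta\to0$, uniformly in $r$ and in $s,s'\in G$. By Lemma \ref{distortion}, the projection $p$ from $L$ to $L'$ along $\tau$ is defined on a neighborhood of any fixed width of the rays $\gamma_s$, $s\in G$. It moves points near $\gamma_s(r)$ by at most $C\delta e^{-ar}$. If $\beta$ is a H\"older exponent of the metric, $p$ changes lengths there by a factor $1+O(\delta^\beta e^{-a\beta r})$. By Lemma \ref{straighten}, $p\circ\gamma_s$ stays within $o(1)$ of a ray $\gamma'_{\sigma(s)}$, where $\sigma(s)=s+o(1)$.

A geodesic joining two points of $\gamma_s\cup\gamma_{s'}$ stays at bounded distance from these rays, and spends a bounded time near each level $r$. The same holds in $L'$. The errors in length are summable over the levels. Applying $p$ and $p^{-1}$ to such geodesics, we obtain
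\begin{equation}\label{almost}
d(py,pz)=d(y,z)+o(1)\qquad\text{for } y,z\in\gamma_s\cup\gamma_{s'} .
\end{equation}

With $s=s'$, this shows that $p\gamma_s(r)$ is within $o(1)$ of $\gamma'_{\sigma(s)}(r)$. So $g_{-r}h_sv$ and $g_{-r}h_{\sigma(s)}v'$ are at distance $o(1)$. For $s\ne s'$, combine \eqref{almost} with the identity
\[
\lim_{r\to\infty}\big(d(\gamma_s(r),\gamma_{s'}(r))-2r\big)=2\log|s-s'| .
\]
We find that $\sigma$ is bi-Lipschitz on $G$ with constant $1+o(1)$. Changing variables by $\sigma$ gives
\[
|f_T(v')-f_T(v)|\le2\epsilon\max|f|+o(1),
\]
uniformly in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ue}]
Let $m_+$ and $m_-$ be the largest and smallest integrals of $f$ with respect to $h$-invariant probability measures. The function $f_T\circ g_T$ is the average of $f$ along horocycle arcs of length $e^T$. Hence $\max f_T\to m_+$ and $\min f_T\to m_-$.

By Lemma \ref{equicontinuous}, some sequence $f_{T_n}$ with $T_n\to\infty$ converges uniformly to a function $f_\infty$. Let $\mu$ be an invariant measure with $\int f\,d\mu=m_+$. The measures $(g_{T_n})_*\mu$ are $h$-invariant and give $f_{T_n}$ the integral $m_+$. So a weak limit $\mu'$ of them satisfies
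\[
\int f_\infty\,d\mu'=m_+=\max f_\infty .
\]
By Theorem \ref{main}, $\mu'$ has full support. Thus $f_\infty$ is constant, and $m_+=m_-$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{sec-counter}

Let $\Gamma<\mathrm{PSL}_2(\mathbb{R})$ be the group of a closed hyperbolic surface, and fix $o\in\HH$. Give the set of subsets of $\Gamma o$ the product topology. For $A\subset\Gamma o$, let $\Sigma$ be the closure of the $\Gamma$-orbit of $A$. Then
\[
M=(\HH\times\Sigma)/\Gamma
\]
is a compact lamination by hyperbolic surfaces. We choose $A$ to be uniformly recurrent and to stay away from a horocycle, using a hierarchical construction of the kind familiar for minimal subshifts.

\subsection{The construction}

Fix a horocycle $\mathcal{H}$ at distance at least $1$ from $o$, whose center is fixed by no non-trivial element of $\Gamma$. Let $(a_n)_{n\ge1}$ be a sequence of non-trivial elements of $\Gamma$ in which each of them appears infinitely often. Let $r_0\ge1$ be larger than the diameter of $\HH/\Gamma$.

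We define inductively radii $r_n\ge100r_{n-1}$, and write $B_n$ for the closed disc of radius $r_n$ about $o$. A \emph{tile of level $k$} is a disc $\gamma B_k$ with $\gamma\in\Gamma$. For $n\ge1$ we also define a finite family $\mathcal{T}_n$ of tiles in $B_n$, of levels less than $n$, such that:
\begin{enumerate}[(a)]
\item $\mathcal{T}_n$ contains $B_{n-1}$ and $a_n^{q_n}B_{n-1}$, for some $q_n\ge n$;
\item each tile of level $k$ is at distance at least $r_k$ from $\partial B_n$, from every other tile of level at least $k$ and, unless it is $B_{n-1}$, from $\mathcal{H}$;
\item for each $k<n$, no tile of level $k$ can be added to the tiles of level at least $k$ without violating (b).
\end{enumerate}
To achieve this, first take $q_n$ so large that $a_n^{q_n}B_{n-1}$ is far from $B_{n-1}$ and from $\mathcal{H}$. Next take $r_n$ large. Then add tiles for as long as possible, in decreasing order of level.

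Define
\[
A_0=\{o\},\qquad A_n=\bigcup_{\gamma B_k\in\mathcal{T}_n}\gamma A_k,\qquad A=\bigcup_nA_n .
\]
The tiles of $\mathcal{T}_n$ are disjoint, so $A\cap B_n=A_n$. Call $\gamma B_k$ a \emph{$k$-copy} if $A\cap\gamma B_k=\gamma A_k$. Every tile of level $k$ in $\mathcal{T}_n$ is a $k$-copy.

\subsection{Minimality}

\begin{lem}\label{recurrent}
For $n>k$, every disc $D\subset B_n$ of radius $40r_k$ contains a $k$-copy. Consequently, the lamination $M$ is minimal.
\end{lem}

\begin{proof}
Let $Z$ be a horocycle, or a circle of radius at least $2\rho$. Every disc of radius $2\rho$ contains a disc of radius $\rho$ whose interior misses $Z$: move the center a distance $\rho$ away from $Z$, along a normal to $Z$.

First let $D'\subset B_n$ be a disc of radius $20r_k$ whose interior misses all tiles of $\mathcal{T}_n$ of level greater than $k$. It contains a disc $D''$ of radius $10r_k$ whose interior also misses $\mathcal{H}$. Choose $\gamma o$ within $r_k$ of the center of $D''$. By (c), $\gamma B_k$ is at distance less than $r_k$ from a tile of level $k$ in $\mathcal{T}_n$. This tile lies in $D''$. So $D'$ contains a $k$-copy.

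We now argue by induction on $n$. The diameter of $D$ is less than $r_{k+1}$, so $D$ meets at most one tile $T=\gamma B_j\in\mathcal{T}_n$ with $j>k$. If there is none, the previous paragraph applies. If $D\subset T$, apply the induction hypothesis to $\gamma^{-1}D\subset B_j$.

In the remaining case, $D$ meets $\partial T$ and contains a disc $D'$ of radius $20r_k$ whose interior misses $\partial T$. If this interior is outside $T$, the second paragraph applies to $D'$. If it is inside $T$, then $\gamma^{-1}D'$ lies within $80r_k$ of $\partial B_j$. By (b), it misses the tiles of $\mathcal{T}_j$ of level greater than $k$, and the second paragraph applies to $\gamma^{-1}D'\subset B_j$. In each case $D$ contains a $k$-copy.

It follows that every finite pattern of $A$ reappears within bounded distance of every point of $\HH$. So $\Gamma$ acts minimally on $\Sigma$.
\end{proof}

\begin{lem}
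The affine action on $T^1\F$ is minimal, and the horocycle flow is not.
\end{lem}

\begin{proof}
Suppose that $K$ is a proper minimal set of the affine action. It gives closed sets $K_{A'}\subset\bd\HH$, for $A'\in\Sigma$, which vary upper semicontinuously and satisfy $K_{\gamma A'}=\gamma K_{A'}$. By Lemma \ref{collapse}(i), $K_A$ is non-empty and lies in the interior of a proper closed arc $I$.

Let $a\in\Gamma$ be non-trivial, with repelling fixed point outside $I$. Along the indices $n$ with $a_n=a$, property (a) gives $a^{-q_n}A\to A$. So $K_A\subset a^{q_n}I$ for these large $n$, and $K_A$ consists of the attracting fixed point of $a$. Pairs of fixed points of elements of $\Gamma$ are dense in $\bd\HH\times\bd\HH$. We can therefore choose two such elements with different attracting points, a contradiction.

Finally, the function $(z,A')\mapsto\min\{1,d(z,A')\}$ descends to a continuous function on $M$, which vanishes at $(o,A)$. By (b), every point of $A$ is at distance at least $1$ from $\mathcal{H}$. So this function equals $1$ along the horocycle $\mathcal{H}\times\{A\}$, which is therefore not dense.
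\end{proof}

This completes the proof of Theorem \ref{counter}.

\end{document}
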